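# Local-to-Global Rigidity for Symmetric Spaces of Higher Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the quasi-isometry type of an irreducible symmetric space of noncompact type and rank at least three can be recognized from balls of a single radius. If every $R$-ball in a length space is $(L,A)$-quasi-isometric to a ball in the symmetric space, and $R/A$ exceeds a constant depending only on $L$ and the model, then the length space is quasi-isometric to a locally symmetric manifold. There are counterexamples in ranks one and two. The proof corrects an approximate cocycle, using a parametrix assembled from a contracting homotopy on the model space.

## 1. Introduction

In 1987, Gromov [Gr] showed that hyperbolicity can be detected locally. A geodesic space that is simply connected at a given scale, and whose balls of one sufficiently large radius are $\delta$-hyperbolic, is itself hyperbolic. Ten years later, Kleiner and Leeb [KL] (see also [EF]) determined the large-scale geometry of an irreducible symmetric space $X$ of noncompact type and rank at least two. Every quasi-isometry of $X$ lies at bounded distance from an isometry. Every finitely generated group quasi-isometric to $X$ has a finite normal subgroup whose quotient is a cocompact lattice in the isometry group $G$ of $X$.

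The theorems of Kleiner and Leeb concern maps defined on the whole space. Comparison with Gromov's theorem raises the following question. *If all balls of one large radius in a space $Y$ are uniformly quasi-isometric to balls in $X$, must $Y$ be quasi-isometric to a quotient of $X$?* This is the quasi-isometric form of the local-to-global problem posed for graphs by Benjamini, Ellis, and Georgakopoulos (see [ST]). As far as I know, it has not been settled for any irreducible space of higher rank. The difficulty is that overlapping balls are related by isometries of $X$ only approximately, and the errors can accumulate around long loops.

This paper answers the question in rank at least three. We need two definitions. An *$(L,A)$-chart of radius $R$* at $y\in Y$ is a map $\varphi\colon B(y,R)\to X$ such that
$$L^{-1}d_Y(p,q)-A\le d_X(\varphi(p),\varphi(q))\le L\,d_Y(p,q)+A,$$
and such that every point of $B(\varphi(y),R/L)$ is within $A$ of the image. We say $Y$ is *simply connected at scale $A$* if the simplicial $2$-complex with vertex set $Y$, whose simplices are the sets of at most three points with diameter at most $A$, is simply connected.

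**Theorem A.** *Let $X$ be an irreducible symmetric space of noncompact type. Suppose that $X$ has rank at least three, or is the symmetric space of $\mathrm{Sp}(n,2)$ with $n\ge2$, $\mathrm{SO}^*(10)$, or $E_{6(-14)}$. For each $L\ge1$ there is a constant $\kappa$ with the following property. Let $A\ge1$ and $R\ge\kappa A$, and let $Y$ be a length space with an $(L,A)$-chart of radius $R$ at every point.*

*(a) $Y$ is quasi-isometric to a complete manifold $\Gamma\backslash X$, with constants depending only on $X$, $L$, and $A$.*

*(b) If $Y$ is simply connected at scale $A$, then $Y$ is quasi-isometric to $X$.*

No homogeneity, smoothness, or local finiteness is required of $Y$, and $L$ need not be close to $1$. The radius depends linearly on $A$, as it does on $\delta$ in Gromov's theorem. In particular there is an $\epsilon>0$ such that (a) holds whenever, for one large $R$, all pointed $R$-balls in $Y$ are within Gromov–Hausdorff distance $\epsilon R$ of an $R$-ball in $X$. If $Y$ is bounded, for example a finite graph, then $\Gamma$ is a cocompact lattice, and so is arithmetic by Margulis's theorem.

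For groups we obtain quasi-isometric rigidity from a single ball, with a constant independent of the generating set.

**Corollary B.** *Let $X$ be as in Theorem A. For each $L\ge1$ there is a constant $\kappa'$ with the following property. Suppose a Cayley graph of a finitely generated group $\Delta$ has an $(L,A)$-chart of radius $R$ at the identity, where $A\ge1$ and $R\ge\kappa'A$. Then either $\Delta$ is finite, or it has a finite normal subgroup whose quotient is a cocompact lattice in $G$.*

Rank three is the least rank that suffices in general.

**Proposition C.** *Let $X$ be real hyperbolic space of dimension at least three, or the rank two space $\mathrm{SL}_3(\mathbb H)/\mathrm{Sp}(3)$. For every $R$ there is a simply connected homogeneous Riemannian manifold that has $(2,1)$-charts of radius $R$ at all points and is not quasi-isometric to $X$.*

The remaining spaces of rank two are not decided here, and the proof gives no explicit value of $\kappa$.

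The closest earlier results are these.

- De la Salle and Tessera [ST] proved local-to-global rigidity for Cayley graphs of torsion-free lattices in simple Lie groups. There the balls are assumed to be exactly isomorphic.
- Min-Oo and Ruh [MR] used vanishing theorems to deform almost flat Cartan connections of noncompact type to flat ones. They work on compact manifolds, with a smallness condition that depends on the diameter.
- Grayevsky [Gy] proved rigidity of higher rank lattices under sublinear bilipschitz equivalence, a hypothesis that involves all large scales.

Our method follows the one Lee [L] uses to construct asymptotically hyperbolic Einstein metrics. He inverts the linearized operator on the model space, in a range of weights fixed by its characteristic exponents. He then pieces together copies of the model inverse by a technique of Råde, and uses the result to correct an approximate solution. Here the approximate solution is the family of transition isometries between charts. The linearized operator is the coboundary with coefficients in the Lie algebra $\mathfrak g$ of $G$.

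To see why the rank matters, write $X$ in horospherical coordinates, with nilpotent Lie algebra $\mathfrak n$. The characteristic exponents of the exterior derivative on $\mathfrak g$-valued forms are the weights of $H^j(\mathfrak n,\mathfrak g)$. By Kostant's theorem, such a weight differs from the highest root in at most $j$ simple roots. When $j$ is less than the rank, there is therefore a direction at infinity in which the corresponding component decays. The obstruction to correcting a cocycle lies in degree two.

To state the resulting estimate, fix $o\in X$ and an inner product on $\mathfrak g$ invariant under its stabilizer $K$. At $x=go$, measure $v\in\mathfrak g$ by $|v|_x=|g^{-1}v|$.

**Theorem D.** *Let $X$ be as in Theorem A. There is a constant $C$ such that for every $\eta>0$ there are $T_0>0$ and linear operators $h,E$ on smooth $\mathfrak g$-valued forms satisfying*
$$f=dhf+hdf+Ef\qquad(\deg f\le2),$$
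$$|hf|_x\le C\sup_{B(x,T_0)}|f|\quad(\deg f\le3),\qquad |Ef|_x\le\eta\sup_{B(x,T_0)}|f|\quad(\deg f\le2).$$

Several ingredients are borrowed. Homotopies along flows were used for $L^p$-cohomology by Pansu [P] and by Bourdon and Rémy [BR]. The algebraic homotopy is that of Rumin [Ru] and of Čap, Slovák, and Souček [CSS]. The final iteration is modeled on the correction of almost homomorphisms by Grove, Karcher, and Ruh [GKR]. For vanishing below the rank with isometric $L^p$ coefficients, see [BBBS].

Chapter 2 shows that coarse charts have transition isometries satisfying the cocycle condition up to an exponentially small error. Chapter 3 proves Theorem D and a discrete version of it. We assemble the parametrix in Chapter 4 and correct the cocycle in Chapter 5. Chapter 6 contains the proofs of Theorem A, Corollary B, and Proposition C.

## 2. Coarse Charts

In this chapter $X$ is irreducible, of noncompact type, and of rank at least two. We identify $G$ with $\operatorname{Aut}(\mathfrak g)$, denote its identity component by $G^0$, and write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition at $o$. The inner product on $\mathfrak g$ is the one given by the Killing form and the Cartan involution.

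Throughout the paper, $C$ denotes a positive constant depending only on $X$. Let $\|g\|$ be the operator norm on $\mathfrak g$, and put $|g|=d_X(o,go)$. Then
$$e^{|g|/C}\le\|g\|=\|g^{-1}\|\le e^{C|g|},\qquad |g|\le C\|g-1\|.$$

**Lemma 2.1.** *If $g\in G$ moves every point of $B(o,\rho)$ by at most $D$, then $\|g-1\|\le Ce^{CD-\rho/C}$.*

*Proof.* Let $H$ range over the $K$-orbit of a fixed unit vector in $\mathfrak p$, and put $a=\exp(\rho H)$. Both $aga^{-1}$ and $a^{-1}ga$ have norm at most $e^{CD}$. The operator $\operatorname{ad}H$ is symmetric, and its spectrum is independent of $H$. Hence the blocks of $g$ between its distinct eigenspaces have norm at most $e^{CD-\rho/C}$.

Since $[\operatorname{ad}H,g]=\operatorname{ad}(H-gH)\,g$, we get $|H-gH|\le Ce^{CD-\rho/C}$. The vectors $H$ span $\mathfrak p$, and their brackets span $\mathfrak k$, so the estimate follows. ∎

The next result is a combination of published theorems. Let $\omega$ be a nonprincipal ultrafilter and let $\lambda_k\to\infty$. Let $X_\omega$ be the ultralimit of $(X,d_X/\lambda_k,o)$. Let $G_\omega$ be the group of ultralimits of sequences $g_k\in G^0$ with $|g_k|=O(\lambda_k)$.

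**Proposition 2.2.** *Every homeomorphism of $X_\omega$ onto itself normalizes $G_\omega$.*

*Proof.* By [KL, §§1.2 and 5.2], $X_\omega$ is a thick irreducible Euclidean building, and each of its homeomorphisms is a homothety. A homeomorphism therefore induces an automorphism of the spherical building at infinity.

By [KT, KSTT], this spherical building is the one associated with $G$ over Robinson's real closed field $F$, and $G_\omega$ acts as $G^0(F)$. This group is generated by the root groups. In an irreducible Moufang building of rank at least two, the root group of a half-apartment consists of all automorphisms that fix every chamber having a panel in its interior [TW]. Thus every automorphism permutes the root groups and normalizes $G^0(F)$.

Finally, $X_\omega$ has no Euclidean factor, so its isometries are determined by their action at infinity. ∎

We now obtain a local form of quasi-isometric rigidity that is linear in the additive constant.

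**Proposition 2.3.** *Given $L,N\ge1$, there is an integer $k\ge N$ with the following property. If $A\ge1$ and $f$ is an $(L,A)$-chart of $X$ at $o$ with radius at least $k^2A$, then some $g\in G$ satisfies $d_X(f(x),gx)\le kA$ on $B(o,NkA)$.*

*Proof.* Suppose there is a counterexample $(f_k,A_k)$ for each $k$. We may assume $f_k(o)=o$. Put $\lambda_k=kA_k$. We omit the index $k$ and take all limits along $\omega$. Call a quantity *negligible* if it is $O(e^{-\tau\lambda})$ for every fixed $\tau$.

*Step 1: an approximate homomorphism.* The ultralimit of $f$ is a bilipschitz homeomorphism of $X_\omega$. For fixed $T$, Proposition 2.2 implies
$$\lambda^{-1}\sup_{g\in G^0,\ |g|\le T\lambda}\ \inf_{g'\in G^0}\ \sup_{x\in B(o,T\lambda)}d_X(f(gx),g'f(x))\to0,$$
for otherwise a sequence of bad elements $g$ would contradict it. By a diagonal choice, there are $T=T_k\to\infty$, with $2T\le k$, and elements $\sigma(g)\in G^0$ such that
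$$d_X(f(gx),\sigma(g)f(x))\le\lambda/T\qquad(|g|\le T\lambda,\ x\in B(o,T\lambda)).\tag{2.1}$$
Take $\sigma(1)=1$. Note that $|\sigma(g)|\le L|g|+o(\lambda)$.

If $|g|,|g'|\le T\lambda/2$, then $\sigma(gg')^{-1}\sigma(g)\sigma(g')$ moves each point of $f(B(o,T\lambda/2))$ by at most $3\lambda/T$. This set is $A$-dense in $B(o,T\lambda/(2L)-2A)$. By Lemma 2.1,
$$\|\sigma(gg')^{-1}\sigma(g)\sigma(g')-1\|\ \text{ is negligible, uniformly in }g,g'.\tag{2.2}$$

*Step 2: an exact homomorphism.* Fix a torsion-free cocompact lattice $\Gamma_0\subset G^0$, and a finite presentation with a symmetric generating set. Then $\operatorname{Hom}(\Gamma_0,G)$ is the zero set $V$ of a real polynomial $p$ in the matrices assigned to the generators. The Hörmander–Łojasiewicz inequality [H] gives constants $a,b,C'>0$ such that
$$\operatorname{dist}(x,V)^a\le C'|p(x)|(1+|x|)^b\quad\text{for all }x.$$
For generators $s$ we have $\|\sigma(s)\|=e^{o(\lambda)}$, and $p$ is negligible at the tuple $(\sigma(s))$ by (2.2). Hence there is a homomorphism $\sigma'\colon\Gamma_0\to G$ with $\sigma'(s)-\sigma(s)$ negligible for each generator.

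Let $\gamma\in\Gamma_0$ satisfy $|\gamma|\le(N+1)\lambda$. Write $\gamma=s_1\cdots s_n$ with $n=O(\lambda)$, and let $\gamma_j=s_1\cdots s_j$. Then
$$\sigma'(\gamma)\sigma(\gamma)^{-1}=\prod_{j=1}^n\sigma(\gamma_{j-1})\sigma'(s_j)\sigma(\gamma_j)^{-1}.$$
Since $|\sigma(\gamma_j)|=O(\lambda)$, each factor differs negligibly from $1$ by (2.2), and therefore so does the product. Together with (2.1), this gives
$$d_X(\sigma'(\gamma)o,f(\gamma o))=o(\lambda)\quad\text{uniformly for }|\gamma|\le(N+1)\lambda.\tag{2.3}$$

*Step 3: superrigidity.* By Margulis's superrigidity theorem [M, Chapters VII and IX], a homomorphism $\Gamma_0\to G$ either has relatively compact image or is conjugation by an element of $G$.

Suppose $\sigma'$ has relatively compact image. Fix $\gamma\ne1$ in $\Gamma_0$ and let $u=\sigma'(\gamma)$. Its eigenvalues have modulus one. With $n=\dim\mathfrak g$, polynomial interpolation at the eigenvalues gives $\|u^j\|\le n\,j^n(1+\|u\|)^n$. Thus $|u^j|=o(\lambda)$ for $j=\lfloor\lambda/|\gamma|\rfloor$. But $\gamma$ has positive translation length, so $d_X(o,f(\gamma^jo))$ is at least a fixed positive multiple of $\lambda$. This contradicts (2.3).

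Hence $\sigma'(\gamma)=g\gamma g^{-1}$ for some $g\in G$. By Borel density, $\operatorname{ad}\mathfrak g$ lies in the linear span of finitely many fixed elements of $\Gamma_0$. Since $\operatorname{ad}(gv)=g(\operatorname{ad}v)g^{-1}$, it follows that $\|g\|=e^{o(\lambda)}$, so $|g|=o(\lambda)$. Now (2.3) and cocompactness show that $d_X(f(x),gx)=o(\lambda)$ uniformly on $B(o,N\lambda)$. This is a contradiction. ∎

**Lemma 2.4.** *Given $L,N\ge1$, there is a constant $\kappa$ with the following property. Suppose $A\ge1$, $R\ge\kappa A$, and each $y\in Y$ has an $(L,A)$-chart $\varphi_y$ of radius $R$ with $\varphi_y(y)=o$. Then there are $D\in[A,\kappa A]$, with $ND\le R$, and elements $c_0(y,z)\in G$, defined for $d_Y(y,z)\le ND$, such that $c_0(y,y)=1$, $c_0(z,y)=c_0(y,z)^{-1}$, and*
$$d_X(\varphi_y(p),c_0(y,z)\varphi_z(p))\le D\quad\text{for }p\in B(y,ND)\cap B(z,ND).\tag{2.4}$$
*If $y,z,w$ are pairwise within $ND/2$, then*
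$$\|c_0(y,z)c_0(z,w)c_0(w,y)-1\|\le Ce^{(C-N/(CL))D}.\tag{2.5}$$

*Proof.* Let $k$ be given by Proposition 2.3 for the pair $(2L^2,4LN)$. Put $A_1=4L^2A$ and $D=2kA_1$. Take $\kappa$ large enough that the compositions below are defined.

Choose $\psi\colon B(o,R/L)\to Y$ with $\psi(o)=z$ and $d_X(\varphi_z\psi(x),x)\le A$. The chart inequalities show that $f=\varphi_y\psi$ is a $(2L^2,A_1)$-chart of $X$ at $o$ of radius $k^2A_1$. They also give $d_X(f\varphi_z(p),\varphi_y(p))\le A_1$ for $p$ as in (2.4). The isometry supplied by Proposition 2.3 therefore satisfies (2.4). We make this choice once for each unordered pair of distinct points.

The product in (2.5) moves each point of $\varphi_y(B(y,ND/2))$ by at most $3D$. So it moves each point of $B(o,(N/(2L)-2)D)$ by at most $5D$, and Lemma 2.1 applies. ∎

## 3. Analysis on the Symmetric Space

From now on $X$ is as in Theorem A. Let $\mathfrak s=\mathfrak a\oplus\mathfrak n$ be an Iwasawa subalgebra, and let $S$ be the corresponding group. Let $\beta_1,\dots,\beta_r$ be the simple restricted roots and $H_1,\dots,H_r\in\mathfrak a$ the dual basis. Call a weight $\nu\in\mathfrak a^*$ *good* if $\nu(H_i)>0$ for some $i$.

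**Lemma 3.1.** *For $j\le2$, every weight of $\mathfrak a$ on $H^j(\mathfrak n,\mathfrak g)$ is good.*

*Proof.* Choose positive roots of $\mathfrak g_{\mathbb C}$ compatibly with $\mathfrak n$, and let $\rho$ be half their sum. Each simple root restricts on $\mathfrak a$ to zero or to some $\beta_i$. By Kostant's theorem [Ko], each weight in question is the restriction of
$$w(\Lambda+\rho)-\rho,$$
where $\Lambda$ is the highest root of a simple ideal of $\mathfrak g_{\mathbb C}$ and $w$ is a Weyl group element of length $j$.

This expression differs from $\Lambda$ by a combination of the simple roots occurring in a reduced word for $w$. If none of them restricts to $\beta_i$, its value on $H_i$ is $\Lambda(H_i)>0$. This proves the lemma when $r\ge3$.

In the three rank two cases, it remains to treat $w=s_\alpha s_{\alpha'}$, where $\alpha,\alpha'$ restrict to $\beta_1,\beta_2$ in some order. In Bourbaki's numbering, the Satake diagrams give the following data.

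| Group | Type | Roots over $\beta_1$ | Root over $\beta_2$ |
|---|---|---|---|
| $\mathrm{Sp}(n,2)$ | $C_{n+2}$ | $\alpha_2$ | $\alpha_4$ |
| $\mathrm{SO}^*(10)$ | $D_5$ | $\alpha_4,\alpha_5$ | $\alpha_2$ |
| $E_{6(-14)}$ | $E_6$ | $\alpha_1,\alpha_6$ | $\alpha_2$ |

In each case $\Lambda(H_1)=2$, and the roots over $\beta_1$ are orthogonal both to $\Lambda$ and to the root over $\beta_2$. Hence the weight has value $1$ on $H_1$. ∎

*Proof of Theorem D.* Identify $X$ with $S$. We represent a form $f$ by the function
$$\phi\colon S\to W=\Lambda^*\mathfrak s^*\otimes\mathfrak g,\qquad\phi(s)=s^{-1}\circ f_s\circ dL_s.$$
The pointwise norms of $f$ and $\phi$ are uniformly equivalent.

Choose a basis $(e_i)$ of $\mathfrak s$ consisting of vectors in $\mathfrak a$ and root vectors, with dual basis $(e^i)$. Regard the $e_i$ as left-invariant vector fields. Then $d=\sum e^i\wedge e_i+\partial$, where $\partial$ is the Chevalley–Eilenberg differential. Pullback by right translation by $u\in S$ is
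$$U_u\phi(s)=\varrho(u)\phi(su),$$
where $\varrho$ is the natural representation on $W$. It commutes with $d$.

Decompose $W$ into $\mathfrak a$-weight spaces $W_\nu$, and write $d=d_0+d_1$, where $d_1=\sum_{e_i\in\mathfrak n}e^i\wedge e_i$. The operator $d_0$ preserves weights. Each term of $d_1$ lowers the weight by a positive root.

*Step 1: a homotopy for $d_0$.* Fix $t>0$. If $\nu$ is good, choose $H=H_i$ with $\nu(H)>0$. On $W_\nu$-valued functions set
$$k=\iota_H\int_0^tU_{\exp(-\tau H)}\,d\tau,\qquad e=U_{\exp(-tH)}.$$
Here $U_{\exp(-\tau H)}\phi(s)=e^{-\tau\nu(H)}\phi(s\exp(-\tau H))$. Since $d_1$ anticommutes with $\iota_H$, Cartan's formula gives
$$d_0k+kd_0=1-e.\tag{3.1}$$

If $\nu$ is not good, Lemma 3.1 says that the weight-$\nu$ part of $\Lambda^*\mathfrak n^*\otimes\mathfrak g$ is exact in degrees at most two. Choose a linear contraction in those degrees. Extend it to a map $k$ on $W_\nu$ that anticommutes with exterior multiplication by $\mathfrak a^*$, and put $e=0$. On this weight space,
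$$d_0=\partial_{\mathfrak n}+\sum_{e_i\in\mathfrak a}e^i\wedge(e_i+\nu(e_i)).$$
So (3.1) holds here too, in degrees at most two.

*Step 2: a homotopy for $d$.* The operator $B=1-dk-kd$ commutes with $d$. In degrees at most two it equals $e-(d_1k+kd_1)$. Let $m$ be the number of weights of $W$. Then
$$1-B^m=dk_1+k_1d,\qquad k_1=\sum_{j<m}B^jk.$$
Since $d_1k+kd_1$ strictly lowers weights, its $m$th power is zero. Thus every nonzero term in the expansion of $B^m$ contains a factor $e$.

To estimate these operators, consider finite sums $\sum_Ie_IM_I$. Here $e_I$ is a product of root vector fields, and
$$M_I\phi(s)=\int\mu_I(dH)\,\phi(s\exp(-H))$$
for a compactly supported $\operatorname{End}(W)$-valued measure $\mu_I$ on the closed positive chamber. Call the sum of the total variations of the $\mu_I$ the *size* of the expression. For a root vector $e_\alpha$,
$$(e_\alpha\phi)(s\exp(-H))=e^{-\alpha(H)}\,e_\alpha\big[\phi(\,\cdot\,\exp(-H))\big](s),$$
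and $e^{-\alpha(H)}\le1$ on the chamber. Products of such expressions can therefore be put in the same form, with all derivatives on the left, and size is submultiplicative.

The operators $k$ and $d_1$ have size at most $C$, and $e$ has size at most $Ce^{-t/C}$. Hence, in the degrees we need, $k_1$ has size at most $C$ and $B^m$ has size at most $Ce^{-t/C}$. Their orders are bounded independently of $t$.

*Step 3: smoothing.* Fix $\chi\in C_c^\infty(\mathfrak s)$ with integral one, and put
$$\Sigma=\int\chi(v)U_{\exp v}\,dv,\qquad k_0=-\int\chi(v)\int_0^1\iota_vU_{\exp\tau v}\,d\tau\,dv.$$
Then $\Sigma$ commutes with $d$, and $1-\Sigma=dk_0+k_0d$. The operator $k_0$ is bounded in the sup norm. So is each $\Sigma e_I$, by integration by parts on $S$. Set
$$h=k_0+\Sigma k_1,\qquad E=\Sigma B^m.$$
Then $1=dh+hd+E$ in degrees at most two. Both operators are integrals against compactly supported measures on $S$, with total variations at most $C$ and $Ce^{-t/C}$ respectively. It remains only to take $t$ large. ∎

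We need a discrete form of this estimate. A *net* is a subset of $X$ that is $\frac12$-separated and $2$-dense. A $q$-cochain on a net is a $\mathfrak g$-valued function of ordered $(q+1)$-tuples, and $\delta$ is the usual coboundary. We measure the value of a cochain at the first vertex of the tuple.

**Corollary 3.2.** *Let $\eta$ and $T_0$ be as in Theorem D. On every net there is a linear operator $P$, lowering degrees by one, such that for every tuple $\sigma$ of diameter at most $s\le100$,*
$$|Pb(\sigma)|\le C\|b\|\quad(\deg b\le3),\qquad|(b-\delta Pb-P\delta b)(\sigma)|\le C\eta\|b\|\quad(\deg b\le2).$$
*Here $\|b\|$ is the supremum over tuples of diameter at most $s+6$ lying within $T_0+200$ of $\sigma$.*

*Proof.* Take a smooth partition of unity $(\psi_z)$ indexed by the net, with $\operatorname{supp}\psi_z\subset B(z,3)$ and $|d\psi_z|\le C$. Define
$$Jb=\sum b(z_0,\dots,z_q)\,\psi_{z_0}\,d\psi_{z_1}\wedge\dots\wedge d\psi_{z_q}.$$
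Let $If(\sigma)$ be the integral of $f$ over the geodesic simplex obtained from $\sigma$ by successive coning. Then $dJ=J\delta$ and $\delta I=Id$.

We have $IJb(\sigma)=b(\tau\sigma)$, where $\tau$ is a real chain map preserving the augmentation. The vertices of $\tau\sigma$ lie within $3$ of the convex hull of $\sigma$. Define inductively
$$j\sigma=z_0*(\sigma-\tau\sigma-j\partial\sigma),$$
where $z_0$ is the first vertex of $\sigma$ and $z_0*$ prefixes $z_0$ to each tuple. Then $\partial j+j\partial=1-\tau$. The vertices of $j\sigma$ also lie within $3$ of the hull. For $s\le100$ and the degrees in question, its coefficients have bounded absolute sum.

Put $Pb=b\circ j+IhJb$. Then $b-\delta Pb-P\delta b=IEJb$. The estimates follow from Theorem D, because $|v|_x\le e^{Cd_X(x,x')}|v|_{x'}$. ∎

## 4. Approximate Atlases and the Parametrix

Let $Z$ be a set. Suppose elements $c(y,z)\in G$ are given on a symmetric set of pairs containing the diagonal, with $c(y,y)=1$ and $c(z,y)=c(y,z)^{-1}$. Put $\ell(y,z)=|c(y,z)|$ when this is defined, and $\ell(y,z)=\infty$ otherwise. We call $(Z,c)$ an *$(\epsilon,T)$-atlas* if the following hold.

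1. If two of the three lengths determined by $y,z,w$ are at most $T$, then the third is finite, and $\|c(y,z)c(z,w)c(w,y)-1\|\le\epsilon$ for every ordering of the three points.
2. $\ell(y,z)\ge1$ for $y\ne z$.
3. For every $y\in Z$ and $x\in B(o,T-2)$, there is $z\in Z$ with $d_X(c(y,z)o,x)\le2$.

We always assume that $T\ge200$, and that $\epsilon$ is smaller than a constant depending only on $X$. The constants $C$ in this chapter and the next are independent of $\epsilon$, $T$, and $\eta$.

Fix $y\in Z$. For $\ell(y,z)\le T$, put $g_z=c(y,z)$ and $p_y(z)=g_zo$. By condition 1,
$$g_z^{-1}g_w=u\,c(z,w),\qquad\|u-1\|\le\epsilon.\tag{4.1}$$
Thus $d_X(p_y(z),p_y(w))$ differs from $\ell(z,w)$ by at most $C\epsilon\le\frac1{10}$. The image of $p_y$ extends to a net by adding points outside $B(o,T-2)$.

Let $\mathcal K$ be the $2$-complex on $Z$ whose simplices are the sets of at most three points with pairwise lengths at most $20$.

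**Lemma 4.1.** *(a) If $\ell(z,w)\le T-5$, there is an edge path from $z$ to $w$ with at most $\ell(z,w)+1$ edges, each of length less than $5.5$, that stays within $\ell(z,w)+2$ of $z$.*

*(b) An edge loop staying within $\rho\le T-5$ of a point $y$ bounds a disk in $\mathcal K$. The number of triangles is bounded in terms of $\rho$ and the number of edges.*

*Proof.* For (a), divide the geodesic from $o$ to $p_z(w)$ into pieces of length at most one, and apply condition 3 to the division points.

For (b), work with $p_y$. Insert an approximate midpoint in each edge. This uses one triangle per edge, and makes the distances between successive vertices at most $13$. Join $o$ to the vertices by geodesics, and divide all these geodesics into the same number of equal pieces of length at most one. By convexity of $d_X$, the resulting quadrilaterals have diameter at most $14$. Replacing the interior division points by points of $Z$ increases this to at most $18$. Each quadrilateral then bounds two triangles of $\mathcal K$. ∎

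A $q$-cochain on $Z$ is a $\mathfrak g$-valued function on ordered $(q+1)$-tuples. Let $\|b\|_s$ be the supremum of $|b|$ over tuples whose pairwise lengths are at most $s$. Define
$$\delta b(z_0,\dots,z_{q+1})=c(z_0,z_1)\,b(z_1,\dots,z_{q+1})+\sum_{i\ge1}(-1)^ib(z_0,\dots,\widehat{z_i},\dots,z_{q+1}).$$
Condition 1 gives $\|\delta\delta b\|_s\le C\epsilon\|b\|_s$ for $s\le100$.

**Proposition 4.2.** *For every $\eta>0$ there is a number $T_1$ such that every $(\epsilon,T)$-atlas with $T\ge T_1$ carries linear operators $Q_2,Q_3$, lowering degrees by one, with*
$$\|Q_qb\|_{20}\le C\|b\|_{50}\qquad(\deg b=q),$$
$$\|b-\delta Q_2b-Q_3\delta b\|_{20}\le C(\eta+\epsilon)\|b\|_{50}\qquad(\deg b=2).$$

*Proof.* Let $T_1=12(T_0+300)$. For each $y$, transfer cochains to the net containing the image of $p_y$, by the rule
$$\tilde b(p_y(z_0),\dots,p_y(z_q))=g_{z_0}b(z_0,\dots,z_q).$$
This preserves pointwise norms. By (4.1), it intertwines the two coboundaries up to an error of norm $C\epsilon$.

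Transfer the operator of Corollary 3.2 back to $Z$. Call the result $P^y$ on tuples within $T/2$ of $y$, and set $P^yb=0$ on all other tuples. For $s\le60$ we have $\|P^yb\|_s\le C\|b\|_{s+10}$. The error
$$e^yb=b-\delta P^yb-P^y\delta b$$
is bounded by $C(\eta+\epsilon)\|b\|_{s+10}$ on tuples that have pairwise lengths at most $s$ and lie within $T/3$ of $y$.

The operators $P^y$ for nearby points $y$ need not be close to one another, so we patch them one degree at a time. Put $Q_0=0$. For $q=0,1,2$ and a tuple $\sigma$ with first vertex $y$, define
$$Q_{q+1}b(\sigma)=\big((1-\delta Q_q)P^yb\big)(\sigma),\qquad E_q=1-\delta Q_q-Q_{q+1}\delta.$$
By induction, $\|Q_qb\|_s\le C\|b\|_{s+10q}$ when $s+10q\le50$. Moreover, $Q_qb(\sigma)$ depends only on tuples within $q(T_0+300)$ of $y$.

Since $(1-\delta Q_q)\delta=\delta(\delta Q_{q-1}+E_{q-1})$, we have at $\sigma$
$$E_qb=(1-\delta Q_q)(b-P^y\delta b)=(1-\delta Q_q)e^yb+\delta(\delta Q_{q-1}+E_{q-1})P^yb.$$
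The last term is absent when $q=0$. Only values of $e^yb$ within $T/3$ of $y$ occur. Using $\|\delta\delta\|\le C\epsilon$, we obtain inductively
$$\|E_qb\|_s\le C(\eta+\epsilon)\|b\|_{s+10q+10}\qquad(s+10q+10\le50).$$
The case $q=2$, $s=20$ is the required estimate. ∎

## 5. Exact Atlases

**Theorem 5.1.** *There are constants $\epsilon_1$ and $T_1$, depending only on $X$, with the following property. For every $(\epsilon,T)$-atlas with $\epsilon\le\epsilon_1$ and $T\ge T_1$, there are elements $\gamma(y,z)\in G$, defined for $\ell(y,z)\le20$, such that*
$$\|\gamma(y,z)c(y,z)^{-1}-1\|\le C\epsilon,\qquad\gamma(y,z)\gamma(z,w)=\gamma(y,w)$$
*whenever the lengths involved are at most $20$.*

*Proof.* Consider any family $\gamma$ defined on these ordered pairs, and write $\gamma_{yz}=\gamma(y,z)$. Put
$$\mu=\sup\|\gamma_{yz}c(y,z)^{-1}-1\|,\qquad b_{yzw}=\log(\gamma_{yz}\gamma_{zw}\gamma_{yw}^{-1}),\qquad\theta=\|b\|_{20}.$$
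We assume $\mu$ and $\theta$ are small. Tuples with repeated entries are included, so $\gamma_{yy}$ and $\gamma_{yz}\gamma_{zy}$ are within $C\theta$ of $1$.

Extend $\gamma$ to pairs with $20<\ell\le50$ by multiplying along paths given by Lemma 4.1(a). The extension is within $C(\mu+\epsilon)$ of $c$. A triple with pairwise lengths at most $50$ now determines an edge loop of bounded length. By Lemma 4.1(b), this loop bounds a disk with a bounded number of triangles. Its holonomy is thus a bounded product of conjugates, by bounded elements of $G$, of elements within $C\theta$ of $1$. Consequently the extended defect satisfies
$$\|b\|_{50}\le C\theta.$$

Grouping $\gamma_{yz}\gamma_{zw}\gamma_{wv}$ in the two possible ways gives
$$\exp(b_{yzw})\exp(b_{ywv})=\exp(\gamma_{yz}b_{zwv})\exp(b_{yzv}).$$
Therefore $\|\delta b\|_{50}\le C(\epsilon+\mu+\theta)\theta$.

Let $a=Q_2b$, so that $\|a\|_{20}\le C\theta$, and set $\gamma'_{yz}=\exp(-a_{yz})\gamma_{yz}$. Then
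$$\gamma'_{yz}\gamma'_{zw}(\gamma'_{yw})^{-1}=\exp(-a_{yz})\exp(-\gamma_{yz}a_{zw})\exp(b_{yzw})\exp(a_{yw}).$$
So the new defect is $b-\delta a$, up to an error of size $C(\mu+\theta)\theta$. Proposition 4.2 yields
$$\theta'\le C_1(\eta+\epsilon+\mu+\theta)\theta,\qquad\mu'\le\mu+C_1\theta,$$
where $C_1$ depends only on $X$.

Choose $\eta=1/(4C_1)$, which determines $T_1$. Start with $\gamma=c$, for which $\mu=0$ and $\theta\le C\epsilon$, and iterate. If $\epsilon_1$ is small enough, induction shows that $\theta$ is at least halved at each step and that $\mu\le C\epsilon$ throughout. The corrections are summable, and the limit has zero defect. ∎

**Corollary 5.2.** *Suppose in addition that $\mathcal K$ is connected, and decrease $\epsilon_1$ if necessary. Then the $1$-skeleton of $\mathcal K$, with edges of length one, is quasi-isometric to a complete manifold $M=\Gamma\backslash X$, with constants depending only on $X$. If $\mathcal K$ is simply connected, then $M$ is isometric to $X$.*

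*Proof.* Let $U$ be the open ball of radius $3$ about $o$. On $Z\times U$, declare
$$(z,x)\sim(w,x')\quad\text{if }\ \ell(z,w)\le20\ \text{ and }\ x=\gamma(z,w)x'.$$
This forces $\ell(z,w)<7$. The cocycle identity therefore makes $\sim$ an equivalence relation. It has closed graph, and each $\{z\}\times U$ injects into the quotient. Thus the quotient $M$ is a Riemannian manifold locally isometric to $X$.

By condition 3, every point of $M$ has a representative $(z,x)$ with $d_X(o,x)<2.4$. Its closed $\frac12$-ball is compact and lies in that chart, so $M$ is complete.

Consider the map $z\mapsto[z,o]$, whose image is $3$-dense. By Lemma 4.1(a), adjacent vertices are joined by a bounded chain of overlapping charts. Conversely, a path of length $t$ in $M$ is covered by a chain of at most $2t+2$ overlapping charts, whose indices form an edge path. Hence $M$ is connected and the map is a quasi-isometry. Being complete and locally isometric to $X$, the manifold $M$ is a quotient $\Gamma\backslash X$.

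If $\mathcal K$ is simply connected, there are $u_z\in G$ with $\gamma(z,w)=u_z^{-1}u_w$ on edges. Then $[z,x]\mapsto u_zx$ is a local isometry from $M$ to $X$. It is a covering because $M$ is complete, and so it is an isometry. ∎

## 6. Local-to-Global Theorems

*Proof of Theorem A.* Normalize the charts so that $\varphi_y(y)=o$. We will choose $m\ge T_1$ and then $N\ge4L(m+6)$, both depending only on $X$ and $L$. Let $\kappa$, $D$, and $c_0$ be as in Lemma 2.4, and put $T=mD$.

The charts describe $Y$ only at scale $D$, so we first add points to obtain an atlas at unit scale. Let
$$\hat Y=\{(y,g):y\in Y,\ g\in G,\ |g|\le2D\},$$
and define
$$c\big((y,g),(y',g')\big)=g^{-1}c_0(y,y')g'\quad\text{when }d_Y(y,y')\le ND/2.$$
Let $\pi\colon\hat Y\to Y$ be the projection. Taking $p=y'$ in (2.4), we find that whenever $\ell(\hat y,\hat y')$ is finite,
$$L^{-1}d_Y(\pi\hat y,\pi\hat y')-6D\le\ell(\hat y,\hat y')\le L\,d_Y(\pi\hat y,\pi\hat y')+6D.\tag{6.1}$$

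If two of the lengths determined by three points are at most $T$, then (6.1) shows that their projections are pairwise within $ND/2$. By (2.5), the product around the triple is within $Ce^{(C-N/(CL))D}$ of $1$; conjugation by $g$ only changes $C$. Since $D\ge1$, we can choose $N$ so that this is at most $\epsilon_1$. Thus $\hat Y$ satisfies condition 1 of Chapter 4.

Next let $\hat y=(y,g)$ and $x\in B(o,T)$. There is a point $y'$ with $d_X(\varphi_y(y'),gx)\le A$, and it satisfies $d_Y(y,y')\le L(m+4)D$. By (2.4), $d_X(c_0(y,y')o,gx)\le2D$. We can therefore choose $g'$ with $|g'|\le2D$ such that $c(\hat y,(y',g'))o=x$.

Let $Z\subset\hat Y$ be a maximal subset satisfying condition 2. Every point of $\hat Y$ has length less than $1$ from a point of $Z$. Together with condition 1 and the preceding paragraph, this gives condition 3. So $Z$ is an $(\epsilon_1,T)$-atlas.

For $y\in Y$, choose $\iota(y)\in Z$ with $\ell((y,1),\iota(y))<1$. In what follows, $C_L$ denotes a constant depending only on $L$. By (6.1):

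- the projections of adjacent vertices of $\mathcal K$ are within $C_LD$ of each other;
- $d_Y(y,\pi\iota(y))\le C_LD$ and $\ell(z,\iota\pi(z))\le C_LD$;
- if $d_Y(y,y')\le A$, then $\ell(\iota(y),\iota(y'))\le C_LD$.

Choose $m$ large compared with these constants and the ones below. By Lemma 4.1(a), each of the pairs $(z,\iota\pi(z))$ and $(\iota(y),\iota(y'))$ above is joined by an edge path with at most $C_LD$ edges, which stays within $C_LD$ of its initial point. Since $Y$ is a length space, it follows that $\mathcal K$ is connected and that $\iota$ is a quasi-isometry to its $1$-skeleton. The constants depend only on $X$, $L$, and $A$. Corollary 5.2 now proves (a).

For (b), send each edge $\{y,y'\}$ of the scale-$A$ complex of $Y$ to the edge path just described. The boundary of a triangle goes to a loop within $C_LD$ of one point. This loop is null-homotopic by Lemma 4.1(b). So $\iota$ extends to a map of $2$-complexes.

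Given an edge loop in $\mathcal K$, project its vertices to $Y$. Join successive projections by chains with steps at most $A$ and total length at most $C_LD$. The resulting loop is null-homotopic at scale $A$, and hence so is its image under $\iota$. Join each original vertex $z$ to $\iota\pi(z)$. This expresses the difference between the two loops in $\mathcal K$ as a product of conjugates of loops, each lying within $C_LD$ of one point. These too are null-homotopic. Therefore $\mathcal K$ is simply connected, and Corollary 5.2 gives (b). ∎

*Proof of Corollary B.* Put $\rho=\lfloor R/(4L^2)\rfloor$. Let $\tilde\Delta$ be the group with the same generators as $\Delta$, defined by all relations of $\Delta$ of length at most $\rho$. The two Cayley graphs have isometric balls of radius $\lfloor\rho/5\rfloor$. When $\kappa'$ is large, every point of the Cayley graph of $\tilde\Delta$ therefore has a $(2L,C_LA)$-chart of radius $\rho/6$.

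The given chart maps a relation of length at most $\rho$ into the ball of radius $R/L$ about the image of the identity. Cone it off by geodesics, subdivide, and pull back by a coarse inverse of the chart. This expresses the relation as a consequence of relations of length at most $C_LA$. So the Cayley graph of $\tilde\Delta$ is simply connected at scale $C_LA$.

For large $\kappa'$, Theorem A(b) shows that $\tilde\Delta$ is quasi-isometric to $X$. By [KL], it has a finite normal subgroup whose quotient is a cocompact lattice in $G$. By Margulis's normal subgroup theorem [M], every normal subgroup of this lattice is trivial or of finite index. Applying this to the image of the kernel of $\tilde\Delta\to\Delta$ completes the proof. ∎

*Proof of Proposition C.* Let $S$ be the Iwasawa group of $X$. We use two known results.

- A compactly generated locally compact group quasi-isometric to $X$ has a continuous, proper, cocompact isometric action on $X$ [Co].
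- Simply connected completely solvable groups with isometric left-invariant metrics are isomorphic [Al].

Suppose $S'$ is simply connected and completely solvable, has the dimension of $X$, and is quasi-isometric to $X$. It has no nontrivial compact subgroups, so its action on $X$ is free. By the equality of dimensions the action is simply transitive. Hence $S'\cong S$.

It therefore suffices to find completely solvable brackets on the vector space $\mathfrak s$, arbitrarily close to the given bracket but not isomorphic to it. Indeed, the associated left-invariant metrics converge on compact sets in exponential coordinates, which gives $(2,1)$-charts of any prescribed radius.

For real hyperbolic space, $\mathfrak s=\mathbb R\ltimes\mathbb R^{n-1}$, where $1\in\mathbb R$ acts as the identity. Replace the identity by a nearby diagonal matrix that is not scalar.

For $\mathrm{SL}_3(\mathbb H)/\mathrm{Sp}(3)$, we have $\mathfrak s=\mathfrak a\oplus V_1\oplus V_2\oplus V_3$. The $V_i$ are four-dimensional, with weights $\beta_1$, $\beta_2$, and $\beta_1+\beta_2$. The bracket $V_1\times V_2\to V_3$ is quaternion multiplication. Replacing it by any bilinear map $\mu$ gives a completely solvable Lie algebra $\mathfrak s_\mu$.

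By conjugacy of Cartan subalgebras, an isomorphism $\mathfrak s_\mu\to\mathfrak s$ can be chosen to preserve $\mathfrak a$. It then preserves $V_3$, and preserves or interchanges $V_1$ and $V_2$. Thus $\mu$ lies in one of two orbits of the $48$-dimensional group $\mathrm{GL}_4(\mathbb R)^3$. The space of bilinear maps has dimension $64$, so almost every $\mu$ near quaternion multiplication provides an example. ∎
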